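# S-completeness and Θ-reductivity for K-semistable varieties with an arbitrary polarization

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the extension problems that define S-completeness and Θ-reductivity for K-semistable pairs with any polarization $L$ and klt generic fiber. The extension is unique, its new fiber is K-semistable and semi-log canonical, and $L+\varepsilon(K+\Delta)$ is ample on it for all small $\varepsilon>0$. For log Fano pairs this is the theorem of Alper, Blum, Halpern-Leistner and Xu. In general $L$ is nef on the new fiber, and an example shows that it need not be semiample. We deduce that K-semistable limits have a common degeneration, and that a non-reductive automorphism group is detected by a nef test configuration.

*The ground field $k$ is algebraically closed of characteristic $0$.*

## 1. Introduction

The criterion of [AHH23] for the existence of a separated good moduli space consists of two extension problems. Let $R$ be a DVR with uniformizer $\pi$, and let $S$ be one of the surfaces
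$$\text{(ST)}\quad \operatorname{Spec}R[s,t]/(st-\pi),\qquad\qquad (\Theta)\quad \operatorname{Spec}R[t],\ \text{ with } s:=\pi .$$
The group $\mathbb G_m$ acts trivially on $R$ and with weight $-1$ on $t$. Let $0\in S$ be the point $s=t=0$. The problem is to extend an equivariant family from $S\setminus0$ to $S$. The first case is *S-completeness* and the second is *Θ-reductivity*.

Both problems were solved for K-semistable log Fano pairs in [ABHLX20]. For other polarizations, that paper reduces the existence of a polarized extension to two finite generation statements, its Conditions 3.1 and 5.1, and leaves them open. Here we treat all polarizations.

### 1.1. Main theorems

For a pair, or a family of pairs, with a $\mathbb Q$-line bundle $L$, we write
$$D=K+\Delta,\qquad L_\varepsilon=L+\varepsilon D,$$
where $K$ is the relative canonical class. We call $L$ an *adjoint polarization* if $L_\varepsilon$ is relatively ample for all $0<\varepsilon\ll1$. An ample $L$ is an adjoint polarization, and an adjoint polarization is nef. K-semistability for nef $L$ is defined in Section 2.2, and is the usual notion when $L$ is ample.

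**Theorem 1.1.** *Let $R$ be essentially of finite type over $k$, and let $S$ be as in* (ST) *or* (Θ). *Let $(\mathcal X^\circ,\Delta,L)\to S\setminus 0$ be a $\mathbb G_m$-equivariant locally stable family with $L$ relatively ample. Assume that the generic fiber is klt and that the geometric fibers over $\{st=0\}\setminus0$ are K-semistable.*

*Then the family has a unique equivariant locally stable extension $(\mathcal X,\Delta,L)\to S$ on which $L$ is an adjoint polarization. Its geometric fiber over $0$ is K-semistable.*

In particular, both finite generation conditions of [ABHLX20] hold for $L_\varepsilon$ for every small rational $\varepsilon>0$, and the resulting family does not depend on $\varepsilon$.

If $D$ is a rational multiple of $L$, then $L$ is ample on $\mathcal X$. If $L=-D$, the new fiber is also klt, by [Oda13, OS15]. So Theorem 1.1 contains [ABHLX20, Theorems 1.1, 3.3 and 5.2].

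**Corollary 1.2.** *Let two locally stable polarized families over $R$ have isomorphic klt generic fibers and K-semistable geometric special fibers. Then the special fibers degenerate to a common K-semistable slc pair. The degenerations are locally stable test configurations with adjoint polarizations and zero Futaki invariant.*

For log Fano pairs this is due to [BX19]. The reductivity theorem extends as follows.

**Theorem 1.3.** *Let $(X,\Delta)$ be a projective klt pair which is K-semistable for an ample $L$, and suppose that $\operatorname{Aut}(X,\Delta,L)$ is not reductive. Then $(X,\Delta,L)$ has a locally stable test configuration with an adjoint polarization and zero Futaki invariant, whose central fiber is K-semistable and is not isomorphic to $(X,\Delta,L)$.*

Thus K-polystability implies reductivity for every polarization, once nef test configurations are allowed in the definition. When $L=-D$, the test configuration we construct is special, and we recover [ABHLX20, Theorem 1.3].

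One would like $L$ itself to be ample in Theorem 1.1. This is false, and changing the extension does not help.

**Proposition 1.4.** *In each of the cases* (ST) *and* (Θ) *there is a smooth family of complex fourfolds as in Theorem 1.1, with $\Delta=0$, such that $\bigoplus_mH^0(\mathcal X^\circ,mL)$ is not finitely generated over $\mathcal O_S$.*

The method of [ABHLX20] has been carried over to other settings of Fano type, including boundary polarized Calabi–Yau pairs [ABB+23] and adjoint Fano foliated structures [Pap26]. For arbitrary polarizations, reductivity was proved for K-polystable smooth Fano threefolds in [ACC26], using their classification. Other differences between the Fano case and the general one are discussed in [TZ26].

We do not treat families whose generic fiber is not klt, or on which $L$ is only nef away from $0$. We also do not claim that a good moduli space exists for general polarizations.

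### 1.2. Sketch of the proof

As in [ABHLX20], the extension is the Proj of an algebra of sections on $\mathcal X^\circ$. We study the algebras of all the classes $L_\varepsilon$ together.

We first turn K-semistability into an inequality between the weights of filtrations for $L$ and for $L_{-\varepsilon}$ (Proposition 3.1). The filtrations need not be finitely generated. Reading the Futaki invariant as a derivative in the direction of $K$ comes from [DL23, BJ23], and improving a test configuration by the MMP comes from [LX14]. For smooth varieties, the log discrepancy models of [DZ25] and the approximation theorem of [Tru26] are closely related.

Next we apply this inequality after imposing one more vanishing condition, along a divisor over $0\in S$. The Brunn–Minkowski inequality then shows that the asymptotic order of vanishing along that divisor does not drop when we pass from $L$ to $L_\varepsilon$. As a result, the algebra of $L_\varepsilon$ is a klt adjoint algebra, so it is finitely generated by [BCHM10].

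It remains to show that the models do not change infinitely often as $\varepsilon\to0$. We bound their local volumes from below, which bounds the Cartier index of $L$ by [XZ21], and we conclude with the cone theorem. This use of local volumes follows [HQZ25].

## 2. Preliminaries

We follow [KM98, Kol13, Kol23] for singularities and families. Boundaries have rational coefficients, and fibers have dimension $n$. The number $\varepsilon$ is rational, and degrees $m$ are taken sufficiently divisible. The constant $C$ may change from line to line.

### 2.1. Families and the CM degree

A flat projective family of pairs over a smooth base is *locally stable* if $D$ is $\mathbb Q$-Cartier and the fibers are slc. Near the fiber over a point with local coordinates $z_1,\dots,z_l$, this is equivalent to the total pair being slc after $\operatorname{div}(z_1\cdots z_l)$ is added to its boundary [Kol23, Theorem 4.54].

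Let $f\colon\mathcal W\to \bar B$ be a flat projective family over a smooth projective curve. Assume that the general fiber $X$ is slc, that $\Delta$ is horizontal, and that $L$ is a $\mathbb Q$-line bundle with $(L^n\cdot X)>0$. The expansion
$$\deg\det Rf_*\mathcal O(mL)=\frac{(L^{n+1})}{(n+1)!}m^{n+1}-\frac{(K_{\mathcal W/\bar B}\cdot L^n)}{2\,n!}m^n+O(m^{n-1})$$
defines $(K_{\mathcal W/\bar B}\cdot L^n)$. It is the usual intersection number if $\mathcal W$ is nodal in codimension one. Set
$$\mu=\frac{n\,(D\cdot L^{n-1}\cdot X)}{(L^n\cdot X)},\qquad \operatorname{CM}(\mathcal W)=(n+1)\big((K_{\mathcal W/\bar B}+\Delta)\cdot L^n\big)-\mu\,(L^{n+1}).$$

If two families over a curve are identified away from one point, the difference of their CM degrees is defined locally at that point. It is multiplied by the ramification index under base change, and is unchanged when a multiple of the fiber is added to $L$. We use two further properties.

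**(CM1)** Let $p\colon \mathcal W'\to\mathcal W$ be a morphism of flat projective families that is an isomorphism away from one fiber. If $L$ is relatively nef, then $\operatorname{CM}(\mathcal W',p^*L)\le \operatorname{CM}(\mathcal W,L)$. Indeed, $\mathcal O_{\mathcal W}\to p_*\mathcal O_{\mathcal W'}$ is injective, and the higher direct images have support of dimension at most $n-1$.

**(CM2)** Let two families over a smooth surface be identified away from a prime divisor $\operatorname{div}(\tau)$. Assume that both are locally stable, or that both are flat with boundaries given by flat subschemes. Then there is a number $d$ such that their CM degrees differ by $d\cdot\operatorname{ord}(\tau)$ along every smooth curve germ not contained in the divisor. Indeed, the CM degree is the degree of a functorial $\mathbb Q$-line bundle on the base. This bundle is given by Deligne pairings in the first case and by the Knudsen–Mumford expansion in the second.

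### 2.2. K-semistability

Let $(X,\Delta)$ be a projective slc pair and let $L$ be nef with $(L^n)>0$. A *nef test configuration* is a flat, $\mathbb G_m$-equivariantly projective family $\mathcal U\to\mathbb A^1$ with a relatively nef linearized $\mathbb Q$-line bundle, whose fiber over $1$ is $(X,L)$. Its boundary is the closure of $\Delta\times\mathbb G_m$. The Futaki invariant $\operatorname{Fut}(\mathcal U)$ is the CM degree of the compactification over $\mathbb P^1$ that is trivial at infinity.

**Definition 2.1.** The triple $(X,\Delta,L)$ is *K-semistable* if $\operatorname{Fut}\ge0$ for all nef test configurations.

For ample $L$ this is the usual definition. Indeed, by (CM1) we may assume that $\mathcal U$ dominates $X\times\mathbb A^1$, and then its line bundle is a limit of ample extensions of $L$.

Let $(T,\alpha)$ be an ample test configuration of a K-semistable triple, and let $(T_i,\alpha_i)$ be the components of its compactified normalization. Put
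$$K^{\log}=K_{T_i/\mathbb P^1}+\Delta_i+(T_{i,0})_{\rm red}-T_{i,0},$$
where $\Delta_i$ is the closure of the boundary plus the conductor of the general fiber. Then
$$\sum_i\Big((n+1)(K^{\log}\cdot\alpha_i^n)-\mu\,(\alpha_i^{n+1})\Big)\ge0. \tag{2.1}$$
To see this, make a base change of sufficiently divisible degree $e$ and normalize along the central fiber. The Futaki invariant of the result is $e$ times the left side; compare [BHJ17, §§3, 7].

### 2.3. Filtrations

Let $\mathcal F$ be a multiplicative, linearly bounded $\mathbb Z$-filtration of the section ring of an ample class $H$ on a reduced projective scheme $X$ of pure dimension $n$. Its *weight* is
$$W(\mathcal F)=\lim_{m}\frac{(n+1)!}{m^{n+1}}\sum_pp\dim\operatorname{gr}^p_{\mathcal F}H^0(X,mH).$$
If $X$ is irreducible, the limit exists, and $W(\mathcal F)=\lim_r(\beta_r^{n+1})$ [BC11, Theorems 1.11 and 1.14]. Here $\beta_r$ is the polarization, extending $H$, of the compactified test configuration generated by $\mathcal F$ in degree $r$.

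In general, let $\mathcal F_i$ be the image of $\mathcal F$ on the component $X_i$. Then the limit exists and equals $\sum_iW(\mathcal F_i)$. One inequality follows from $\mathcal F\subset\bigoplus\mathcal F_i$. For the other, multiply $\mathcal F_i$ by a fixed section that vanishes on all components except $X_i$.

### 2.4. Results from birational geometry

We use the following three results.

**(B1)** [BCHM10] Let $(Y,\Gamma)$ be a klt pair, projective over an affine variety, with $K_Y+\Gamma$ relatively big. Then its log canonical ring is finitely generated and its log canonical model exists. Moreover, on a variety that is klt for some boundary, every Weil $\mathbb Q$-divisor becomes $\mathbb Q$-Cartier and relatively ample on a small projective modification.

**(B2)** [Laz04, Theorems 11.2.3 and 11.2.21] Let $Y$ be smooth and projective over an affine variety, and let $H$ be relatively big. Write $\mathfrak b_r$ for the base ideal of $|rH|$ and $\mathcal J_r$ for the asymptotic multiplier ideal $\mathcal J(\|rH\|)$. There is a fixed effective divisor $G$ such that
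$$\mathcal J_r\cdot\mathcal O(-G)\subset\mathfrak b_r,\qquad \mathfrak b_{pr}\subset\mathcal J_r^{\,p}$$
for all large divisible $r$ and all $p\ge1$. The proofs, by Nadel vanishing and subadditivity, apply over an affine base.

**(B3)** [XZ21, Corollary 1.4] Let $x$ be a closed point of a klt pair of dimension $l$. Put $\widehat{\operatorname{vol}}(x)=\inf_wA(w)^l\operatorname{vol}(w)$, the infimum being over valuations centered at $x$. Then every $\mathbb Q$-Cartier Weil divisor has Cartier index at most $l^l/\widehat{\operatorname{vol}}(x)$ at $x$.

## 3. An inequality for K-semistable fibers

In this section we derive from K-semistability the inequality on which the rest of the paper depends.

### 3.1. Setup

Let $(B,o)$ be a smooth affine pointed curve with a function $\pi$ such that $\operatorname{div}\pi=o$ and $d\pi$ has no zeros. Let $(X,\Delta,L)\to B$ be locally stable with $L$ ample. Assume that the fibers over $B\setminus o$ are klt and that $X_o$ is K-semistable. Fix a rational $\varepsilon_0>0$ such that $L_\varepsilon$ is ample for $|\varepsilon|\le\varepsilon_0$, and put $V_{m,\varepsilon}=H^0(X,mL_\varepsilon)$.

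Let $A$ denote the log discrepancy with respect to the lc pair
$$\big(X\times\mathbb A^1_t,\ \Delta\times\mathbb A^1+\operatorname{div}(\pi t)\big).$$
We identify its log canonical class with $D$ by means of $d\log\pi\wedge d\log t$.

Let $\mathcal V$ be the set of valuations $v=\operatorname{ord}_E/\operatorname{ord}_E(t)$, where $E$ is a $\mathbb G_m$-invariant prime divisor over $X\times\mathbb A^1$ that lies over $t=0$ and whose center on $B$ is $o$ or the generic point. For $f\in V_{m,\varepsilon}[t^{\pm1}]$ set
$$\hat v(f)=v(f)+m\varepsilon A(v).$$

For each $v\in\mathcal V$ there is a constant $C_v$ such that
$$v(f)\le C_vm\qquad\text{for } f\in V_{m,\varepsilon}\setminus\pi V_{m,\varepsilon},\quad |\varepsilon|\le\varepsilon_0. \tag{3.1}$$
If $v(\pi)=0$, this is a degree bound on the generic fiber. Otherwise, take a resolution of $X$ on which $v|_{k(X)}$ is given by a component of the special fiber. Some component of that fiber has multiplicity $0$ in $\operatorname{div}f$. Intersecting $\operatorname{div}f$ with a component and $n-1$ ample classes bounds the multiplicities of its neighbors in terms of its own multiplicity and $m$. Since the fiber is connected, (3.1) follows.

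Given a finite nonempty set $\Sigma\subset\mathcal V\times\mathbb Q$, define
$$\mathcal R^\Sigma_{m,\varepsilon}=\{f\in V_{m,\varepsilon}[t^{\pm1}]\ :\ \hat v(f)\ge mc\ \text{ for all }(v,c)\in\Sigma\}.$$
Its image in $H^0(X_o,mL_\varepsilon)[t^{\pm1}]$ is the Rees module $\bigoplus_p\mathcal F^pt^{-p}$ of a multiplicative filtration. This filtration is linearly bounded by (3.1). We denote its weight by $W_\Sigma(\varepsilon)$.

### 3.2. The inequality

**Proposition 3.1.** *For all small $\varepsilon>0$,*
$$W_\Sigma(-\varepsilon)\le(1-\mu\varepsilon)\,W_\Sigma(0)+C\varepsilon^2 .$$
*The constant $C$ and the range of $\varepsilon$ are uniform when the valuations in $\Sigma$ are fixed and the numbers $c$ stay bounded.*

*Proof.* Subtracting an integer $a$ from every $c$ adds $(n+1)a(L_\varepsilon^n\cdot X_o)$ to $W_\Sigma(\varepsilon)$. On $X_o$ we have $(L_{-\varepsilon}^n)=(1-\mu\varepsilon)(L^n)+O(\varepsilon^2)$, so this shift does not affect the statement. We may therefore assume that $V_{m,\varepsilon}t^{-m}\subset\mathcal R^\Sigma_{m,\varepsilon}$ for $|\varepsilon|\le\varepsilon_0$.

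*Step 1: a test configuration for $L$.* Fix $\varepsilon>0$ and a large divisible $r$. Choose finitely many homogeneous elements $g_j\in\mathcal R^\Sigma_{r,-\varepsilon}$ whose images generate the Rees module in degree $r$. Include among them generators of $V_{r,-\varepsilon}t^{-r}$.

Let $Y\to X\times\mathbb A^1$ be an equivariant log resolution of our pair on which all valuations in $\Sigma$ appear as divisors and the $g_j$ generate a line bundle $rM$. Then $M=L_{-\varepsilon}$ away from $t=0$.

Let $\Gamma$ be the divisor on $Y$ whose coefficient at $E$ is $1$ if $E\subset\{\pi t=0\}$, and is $\max\{0,1-A(\operatorname{ord}_E)\}$ otherwise. Put
$$N=M+\varepsilon(K_Y+\Gamma).$$
Over $t\ne0$, this is $L$ plus an effective exceptional divisor. For $(v,c)\in\Sigma$,
$$v(N-L)=-\tfrac1r\min_jv(g_j)+\varepsilon A(v)\le-c .$$
Hence $H^0(Y,mN)\subset\mathcal R^\Sigma_{m,0}$.

Let $g$ be a general linear combination of the $g_j$, and let $G=\operatorname{div}(g)/(r\varepsilon)$, where $g$ is viewed as a section of $rM$. The pair $(Y,\Gamma+G)$ is lc, and it becomes klt after subtracting a small multiple of $\operatorname{div}(\pi t)$. Also $N\sim_{\mathbb Q}\varepsilon(K_Y+\Gamma+G)$. By (B1) there is a log canonical model $(Z,\Gamma_Z+G_Z)$ over $B\times\mathbb A^1$. It is the Proj of the section ring of $N$, so it is equivariant and equals $X\times\mathbb G_m$ over $t\neq0$.

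Let $T\subset Z$ be the closure of $X_o\times\mathbb G_m$, and let $\alpha=N_Z|_T$. This is an ample test configuration of $(X_o,L)$, and we use the notation of (2.1) for it. Sections of $m\alpha$ lift to $Z$ for large $m$, so the numbers $a_i=(\alpha_i^{n+1})$ satisfy
$$\sum_ia_i\le W_\Sigma(0). \tag{3.2}$$

*Step 2: adjunction.* Take a resolution of $T_i$ that dominates the trivial test configuration and on which the $g_j$ generate a line bundle $r\beta_i$. Extend $\beta_i$ trivially at infinity. By Section 2.3,
$$\sum_i(\beta_i^{n+1})\longrightarrow W_\Sigma(-\varepsilon)\qquad\text{as } r\to\infty. \tag{3.3}$$

Let $\eta$ be a generic point of the central fiber of $T$. It has codimension two in $Z$. It lies on $T$ and on a component of $\{t=0\}$, and both have coefficient $1$ in $\Gamma_Z$. By the classification of lc surface pairs [Kol13, 2.31–2.32], $T$ is regular at $\eta$, the different has coefficient $1$ there, and $\eta\notin\operatorname{Supp}G_Z$.

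Every divisor of $Z$ appears on $Y$, so the functions $g_j/g$ are regular at $\eta$. Thus $g$ generates both $rM_Z$ and $r\beta_i$ at $\eta$. Restricting $N_Z=M_Z+\varepsilon(K_Z+\Gamma_Z)$ to $T$ now gives
$$\alpha_i=\beta_i+\varepsilon K^{\log}\qquad\text{in codimension one on }T_i. \tag{3.4}$$

*Step 3: intersection numbers.* Write $F$ for the central fiber. By the choice of the $g_j$ we have $\beta_i\ge L_{-\varepsilon}+F$. Since $X_o$ is slc, $K^{\log}\ge D$ along the components of $T_{i,0}$.

By (3.4), $ft^{-m}$ is therefore a section of $m\alpha_i$ over $\mathbb A^1$ for each $f\in H^0(X_o,mL)$. So $\alpha_i\ge L+F$ on the resolution. It follows that $\alpha_i$ and $\beta_i$ are nef, and that
$$a_i\ge(L\cdot\alpha_i^n)+(F\cdot\alpha_i^n).$$
The last term is the degree of $L$ on a component of $X_o$. Together with (3.2), this bounds the $a_i$ above and away from zero.

Put $\theta_i=(K^{\log}\cdot\alpha_i^n)/a_i$. Since $L_{\varepsilon_0}$ is nef,
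$$\theta_i\ge(D\cdot\alpha_i^n)/a_i\ge-1/\varepsilon_0 .$$
By (3.4), $(\alpha_i^n\cdot\beta_i)=a_i(1-\varepsilon\theta_i)$, and this number is nonnegative. The Khovanskii–Teissier inequality gives
$$(\beta_i^{n+1})\le a_i(1-\varepsilon\theta_i)^{n+1}. \tag{3.5}$$

K-semistability, in the form (2.1), says that $(n+1)\sum a_i\theta_i\ge\mu\sum a_i$. Decrease the $\theta_i$, keeping them at least $-1/\varepsilon_0$, until equality holds. This is possible because $\mu>-n/\varepsilon_0$, and it preserves (3.5). The new $\theta_i$ are bounded independently of $r$ and $\varepsilon$. Expanding (3.5) and summing, we get
$$\sum_i(\beta_i^{n+1})\le(1-\mu\varepsilon)\sum_ia_i+C\varepsilon^2 .$$
Now apply (3.2) and (3.3). The constants depend on $\Sigma$ only through the initial shift and an upper bound for $W_\Sigma(0)$, which gives the uniformity. ∎

We will also need the following form of CM minimization. For earlier cases see [WX14, LX14, Hat24].

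**Corollary 3.2.** *Let $(\mathcal W,\mathcal L)\to B$ be a flat projective family with $\mathcal L$ relatively nef, which agrees with $(X,L)$ over $B\setminus o$. Then $\operatorname{CM}(\mathcal W)\ge\operatorname{CM}(X)$.*

*Proof.* By (CM1) we may assume that $\mathcal W$ is normal and dominates $X$. Put $K^{\log}=K_{\mathcal W/B}+\Delta+(\mathcal W_o)_{\rm red}-\mathcal W_o$.

For each component $E$ of $\mathcal W_o$, let $v_E\in\mathcal V$ be the invariant extension of $\operatorname{ord}_E/\operatorname{ord}_E(\pi)$ with $v_E(t)=1$. Then $A(v_E)=v_E(K^{\log}-D)$. For $\Sigma=\{(v_E,-v_E(\mathcal L-L))\}_E$ we get
$$\mathcal R^\Sigma_{m,\varepsilon}=\bigoplus_p(V_{m,\varepsilon}\cap\pi^p\Lambda_{m,\varepsilon})t^{-p},\qquad \Lambda_{m,\varepsilon}=H^0\big(\mathcal W,m(\mathcal L+\varepsilon K^{\log})\big).$$
After adding a multiple of the fiber to $\mathcal L$, we may assume that $\mathcal L+\varepsilon K^{\log}\ge L_\varepsilon$ for $|\varepsilon|\le\varepsilon_0$. By the theory of elementary divisors, the total weight in degree $m$ is then $\dim\Lambda_{m,\varepsilon}/V_{m,\varepsilon}$.

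Compactify both families in the same way, extending $L$ and $D$ so that $L_\varepsilon$ is ample on $\bar X$ for small $|\varepsilon|$. Then $\mathcal L$ is nef and big, and Serre vanishing on $\bar X$ gives
$$W_\Sigma(\varepsilon)=\operatorname{vol}(\mathcal L+\varepsilon K^{\log})-(L_\varepsilon^{n+1}).$$
Let $D'$ be a $\mathbb Q$-Cartier divisor on a blow-up of $\bar{\mathcal W}$ with pushforward $K^{\log}$. Then $\operatorname{vol}(\mathcal L-\varepsilon K^{\log})\ge\operatorname{vol}(\mathcal L-\varepsilon D')$. By differentiability of the volume [BFJ09, Theorem A], the right side equals
$$(\mathcal L^{n+1})-(n+1)\varepsilon(K^{\log}\cdot\mathcal L^n)+o(\varepsilon).$$
Comparing with Proposition 3.1, we obtain
$$(n+1)\big((K^{\log}\cdot\mathcal L^n)-(D\cdot L^n)\big)\ge\mu\big((\mathcal L^{n+1})-(L^{n+1})\big).$$
Since $K^{\log}\le K_{\mathcal W/B}+\Delta$, the corollary follows. ∎

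## 4. S-completeness and Θ-reductivity

In this section we prove Theorem 1.1. One argument covers both cases.

### 4.1. Setup

Choose a subfield $k_1\subset R$ over which the residue field is finite. Then $R$ is the local ring of a closed point on a smooth curve over $k_1$. The extension we construct is the Proj of a section ring defined over $R$, and the required properties can be checked after base change to $\bar k_1$. So we may replace $\operatorname{Spec}R$ by a pointed curve $(B,o)$ as in Section 3, which we shrink when necessary.

Over $t\ne0$, the family is $X\times\mathbb G_m$ for some $X\to B$ as in Section 3. The remaining datum is a second model $X'$ of $X|_{B\setminus o}$ in case (ST), and a family of test configurations of $X|_{B\setminus o}$ in case (Θ). The pair $(\mathcal X^\circ,\Delta)$ is klt and $(\mathcal X^\circ,\Delta+\operatorname{div}(st))$ is lc. Choose $\varepsilon_0$ so that $L_\varepsilon$ is ample on $\mathcal X^\circ$ for $|\varepsilon|\le\varepsilon_0$.

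Let $d$ be $\operatorname{CM}(X')-\operatorname{CM}(X)$ in case (ST), and the Futaki invariant of the generic test configuration in case (Θ). Then
$$d=0. \tag{4.1}$$
In case (ST), apply Corollary 3.2 in both directions. In case (Θ), $d$ is the Futaki invariant of the $\mathbb G_m$-action on a K-semistable central fiber, and $-d$ is that of the inverse action. Both are nonnegative.

Put
$$\mathcal E_{m,\varepsilon}=H^0(\mathcal X^\circ,mL_\varepsilon).$$
This is a finite reflexive $\mathcal O_S$-module, so it is locally free.

Let $X_S=X\times_BS$. The pair $(X_S,\Delta_S)$ is klt, and we write $A^\sharp$ for its log discrepancy. Since $d\log s\wedge d\log t=d\log\pi\wedge d\log t$, we have $A^\sharp(v)=A(v)+v(st)$.

Let $v$ be the order along a component of $\{t=0\}\subset\mathcal X^\circ$. Then $v\in\mathcal V$, $v(s)=0$ and $v(D_{\mathcal X^\circ}-D_{X_S})=A(v)$. Let $\Sigma_0$ be the set of the pairs $(v,-v(L_{\mathcal X^\circ}-L_{X_S}))$ for these $v$. Then
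$$\mathcal E_{m,\varepsilon}=\mathcal R^{\Sigma_0}_{m,\varepsilon},$$
and the kernel of restriction to $X_o\times\mathbb G_m$ is $s\mathcal E_{m,\varepsilon}$.

Write $W=W_{\Sigma_0}$. In case (ST), the lattice computation in Corollary 3.2 gives $W(\varepsilon)=(L_\varepsilon'^{\,n+1})-(L_\varepsilon^{n+1})$. In case (Θ), $\mathcal E_{m,\varepsilon}$ comes from a filtration of $V_{m,\varepsilon}$ by subbundles, so $W(\varepsilon)$ is the top self-intersection of $L_\varepsilon$ on the compactified generic test configuration. In both cases $W$ is a polynomial, and $W'(0)-\mu W(0)=d$. Hence
$$W(-\varepsilon)=(1-\mu\varepsilon)W(0)+O(\varepsilon^2). \tag{4.2}$$

### 4.2. Orders of vanishing

Let $\mathcal V_0\subset\mathcal V$ be the set of valuations centered over $0\in S$. For $v\in\mathcal V_0$ define
$$\sigma_v(\varepsilon)=\inf\{\hat v(f)/m\ :\ m>0,\ 0\ne f\in\mathcal E_{m,\varepsilon}\}.$$
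Multiplication of sections shows that $\sigma_v$ is convex. There is a constant $C_0$, independent of $v$, such that
$$|\sigma_v(\varepsilon)-\varepsilon A(v)|\le C_0\qquad\text{for }|\varepsilon|\le\varepsilon_0. \tag{4.3}$$
For the upper bound, note that $V_{m,\varepsilon}t^{C_0m}\subset\mathcal E_{m,\varepsilon}$ for large $C_0$, and that $mL_\varepsilon$ is free on $X$. For the lower bound, write a homogeneous element of $\mathcal E_{m,\varepsilon}$ as $s^jft^{-p}$ with $j\ge0$ and $f\in V_{m,\varepsilon}\setminus\pi V_{m,\varepsilon}$. Then $ft^{-p}\in\mathcal E_{m,\varepsilon}$, so $p\le C_0m$ by (3.1) applied to a valuation in $\Sigma_0$.

**Proposition 4.1.** *For $v\in\mathcal V_0$ and $0<\varepsilon_1\le\varepsilon_0$, we have $\sigma_v(\varepsilon_1)\ge\sigma_v(0)$.*

*Proof.* Write $\mathcal E=\mathcal E_{m,\varepsilon}$ and $\mathcal E^{\ge\lambda}=\{f\in\mathcal E:\hat v(f)\ge\lambda\}$. Since $v(s)$ and $v(t)$ are positive, the number $\ell(\lambda)=\dim\mathcal E/\mathcal E^{\ge\lambda}$ is finite. The kernel and cokernel of $s$ on this quotient have the same dimension, so
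$$\dim\mathcal E/(\mathcal E^{\ge\lambda}+s\mathcal E)=\ell(\lambda)-\ell(\lambda-v(s)). \tag{4.4}$$
The left side is nondecreasing in $\lambda$.

For $\lambda=mc$ with $c\in\mathbb Q$, the left side is the difference of the total weights defined by $\Sigma_0$ and by $\Sigma_c=\Sigma_0\cup\{(v,c)\}$. After division by $m^{n+1}/(n+1)!$ it therefore converges to
$$g(\varepsilon,c)=W(\varepsilon)-W_{\Sigma_c}(\varepsilon).$$
This function is monotone in $c$, and by (4.3) it vanishes for $c\ll0$, uniformly in $\varepsilon$. Summing (4.4) over $\lambda=mc-jv(s)$ for $j\ge0$ gives
$$u(\varepsilon,c):=\lim_m\frac{\ell(mc)}{m^{n+2}}=\frac1{(n+1)!\,v(s)}\int_{-\infty}^cg(\varepsilon,x)\,dx .$$
By (4.2) and Proposition 3.1, $g(-\varepsilon,x)\ge(1-\mu\varepsilon)g(0,x)-C\varepsilon^2$ uniformly for bounded $x$. Integrating, we obtain
$$u(-\varepsilon,c)\ge(1-\mu\varepsilon)\,u(0,c)-C\varepsilon^2. \tag{4.5}$$

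We now interpret $u$ as a volume. Realize $v$ by a divisor $E$ on a smooth model that is projective over $S$. Then $E$ is projective, since it lies over $0$. Choose a full flag that starts with $E$ and ends at a general point of $E$. It defines a valuation $\nu$ of rank $n+2$ with one-dimensional leaves, which we normalize so that its first coordinate is $\hat v$.

Let $\Omega_\varepsilon\subset\mathbb R^{n+2}$ be the closure of the set of vectors $\nu(f)/m$ with $0\neq f\in\mathcal E_{m,\varepsilon}$. It is convex, and $\Omega_\varepsilon\cap\{x_1\le c\}$ is compact, by (4.3) and the projectivity of $E$. The sections define a birational map, so their values generate the full lattice. By the counting theorem for semigroups [LM09, §2; KK12, §1],
$$u(\varepsilon,c)=b\cdot\operatorname{vol}\big(\Omega_\varepsilon\cap\{x_1\le c\}\big)$$
with $b>0$ depending only on $v$. In particular $u$ is continuous in $c$, and $u(\varepsilon,c)>0$ exactly when $c>\sigma_v(\varepsilon)$.

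Fix $c>\sigma_v(0)$ and put $h(\varepsilon)=u(\varepsilon,c)^{1/(n+2)}$. Multiplication of sections and the Brunn–Minkowski inequality show that $h$ is concave where it is positive. By (4.5), for small $\varepsilon>0$ we have $h(-\varepsilon)>0$ and
$$h(0)-h(-\varepsilon)\le|\mu|\,\varepsilon\,h(0)+O(\varepsilon^2).$$
If $h(\varepsilon_1)>0$, concavity gives $h(\varepsilon_1)\le h(0)+\frac{\varepsilon_1}{\varepsilon}\big(h(0)-h(-\varepsilon)\big)$. Letting $\varepsilon\to0$, we find in all cases that
$$u(\varepsilon_1,c)\le(1+|\mu|\varepsilon_1)^{n+2}\,u(0,c).$$
As $c$ decreases to $\sigma_v(0)$, the right side tends to $0$. Hence $u(\varepsilon_1,\sigma_v(0))=0$, which is the assertion. ∎

Set $\tau_v(\varepsilon)=(\sigma_v(\varepsilon)-\sigma_v(0))/\varepsilon$.

**Corollary 4.2.** *There is $\gamma\in(0,1]$ such that, for all $v\in\mathcal V_0$ and $0<\varepsilon\le\varepsilon_0$,*
$$\tau_v(\varepsilon)\ge0\qquad\text{and}\qquad\tau_v(\varepsilon)+v(st)\ge\gamma A^\sharp(v).$$

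*Proof.* The first inequality is Proposition 4.1. Put $C_1=2C_0/\varepsilon_0$. By convexity and (4.3),
$$\tau_v(\varepsilon)\ge\frac{\sigma_v(0)-\sigma_v(-\varepsilon_0)}{\varepsilon_0}\ge A(v)-C_1 .$$
Since $\tau_v(\varepsilon)+v(st)\ge v(t)=1$, we get $(1+C_1)(\tau_v(\varepsilon)+v(st))\ge A(v)+v(st)$. Take $\gamma=1/(1+C_1)$. ∎

### 4.3. Finite generation

Fix a smooth equivariant model $Y_0$, projective over $S$, which maps to $X_S$ and, over $S\setminus0$, to $\mathcal X^\circ$. Since $(X_S,\Delta_S)$ is klt, the functions $A^\sharp$ and $A_{Y_0}$ are bounded by constant multiples of each other. Over $S\setminus0$, the same holds for $A_{\mathcal X^\circ,\Delta}$ and $A_{Y_0}$.

For $0\le\varepsilon\le\varepsilon_0$, extend the pullback of $L_\varepsilon$ from $\mathcal X^\circ$ to a $\mathbb Q$-divisor $H_\varepsilon$ on $Y_0$ that depends affinely on $\varepsilon$. By (4.3), adding large fixed multiples of the divisors over $0$ arranges that
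$$H^0(Y_0,mH_\varepsilon)=\mathcal E_{m,\varepsilon}.$$

**Proposition 4.3.** *For $0<\varepsilon\le\varepsilon_0$, the $\mathcal O_S$-algebra $\bigoplus_m\mathcal E_{m,\varepsilon}$ is finitely generated. Its Proj $\mathcal X_\varepsilon$ is a flat equivariant extension of $\mathcal X^\circ$, and is klt for some boundary.*

*Proof.* For $v\in\mathcal V_0$ let $\sigma_v^{(r)}=\min\{v(f)/r: 0\ne f\in\mathcal E_{r,0}\}$. Applying (B2) to $H_0$ gives $v(\mathfrak b_r)\le v(\mathfrak b_{pr})/p+v(G)$ for all $p$. Also $v(G)\le CA^\sharp(v)$, since $G$ has a positive log canonical threshold on $Y_0$. Hence
$$\sigma_v^{(r)}\le\sigma_v(0)+\frac Cr A^\sharp(v),$$
with $C$ independent of $v$ and $r$. Fix a large divisible $r>C/(\varepsilon\gamma)$. By Corollary 4.2,
$$\sigma_v^{(r)}<\sigma_v(\varepsilon)+\varepsilon\,v(st)\qquad\text{for all }v\in\mathcal V_0. \tag{4.6}$$

Let $Y\to Y_0$ be an equivariant log resolution of $\mathfrak b_r$, of the boundary, and of the exceptional loci. Let $rM$ be the free part of $|rH_0|$ on $Y$. Over $S\setminus0$ we have $M=L$.

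Let $\Gamma$ have coefficient $1-\delta$ at the divisors over $0$, and coefficient $\max\{0,1-A_{\mathcal X^\circ,\Delta}(E)\}$ at every other divisor $E$. Here $\delta>0$ is small and rational. Put
$$N=M+\varepsilon(K_{Y/S}+\Gamma).$$
Over $S\setminus0$, this is $L_\varepsilon$ plus an effective exceptional divisor. So $H^0(Y,mN)\subset\mathcal E_{m,\varepsilon}$.

Conversely, let $f\in\mathcal E_{m,\varepsilon}$, and let $E\subset Y$ be a divisor over $0$ with associated valuation $v=\operatorname{ord}_E/b\in\mathcal V_0$. The order of $f$ along $E$, as a rational section of $mN$, is
$$b\Big(\hat v(f)-m\sigma^{(r)}_v+m\varepsilon\big(v(st)-\delta/b\big)\Big).$$
There are finitely many such $E$, so by (4.6) these orders are all nonnegative once $\delta$ is small. Therefore $H^0(Y,mN)=\mathcal E_{m,\varepsilon}$.

Since $M$ is semiample, $N/\varepsilon$ is $\mathbb Q$-linearly equivalent over $S$ to the log canonical divisor of a klt pair. Finite generation and the last assertion now follow from (B1). Flatness holds because the modules $\mathcal E_{m,\varepsilon}$ are locally free. ∎

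By flatness, the fiber of $\mathcal X_\varepsilon$ over $0$ has codimension two. So $L$, $\Delta$ and $D$ extend uniquely to Weil $\mathbb Q$-divisors on $\mathcal X_\varepsilon$.

### 4.4. Independence of $\varepsilon$

Call a rational number $\eta\in(0,\varepsilon_0/2)$ *regular* if $L$ and $D$ are $\mathbb Q$-Cartier on $\mathcal X_\eta$.

There are arbitrarily small regular numbers. Indeed, by (B1), each $\mathcal X_\varepsilon$ has a small modification on which $D$ is $\mathbb Q$-Cartier and relatively ample. For $\eta$ slightly larger than $\varepsilon$, the divisor $L_\eta$ is ample on this modification, which is therefore $\mathcal X_\eta$.

**Lemma 4.4.** *If $\eta$ is regular, then $(\mathcal X_\eta,\Delta)\to S$ is locally stable and $(\mathcal X_\eta,\Delta)$ is klt. Moreover, there is $C$ independent of $\eta$ such that $A_{Y_0}(w)\le C\,A_{\mathcal X_\eta,\Delta}(w)$ for every valuation $w$ centered on $\mathcal X_\eta$.*

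*Proof.* For $\varepsilon$ near $\eta$, the divisor $L_\varepsilon$ is ample on $\mathcal X_\eta$. So for $v\in\mathcal V_0$,
$$\sigma_v(\varepsilon)=-v(L_{\varepsilon,\mathcal X_\eta}-L_{\varepsilon,X_S})+\varepsilon A(v).$$
The slope of this affine function is
$$A(v)-v(D_{\mathcal X_\eta}-D_{X_S})=A_{\mathcal X_\eta,\Delta+\operatorname{div}(st)}(v).$$
By convexity the slope is at least $\tau_v(\eta)$. Corollary 4.2 now gives
$$A_{\mathcal X_\eta,\Delta+\operatorname{div}(st)}(v)\ge0,\qquad A_{\mathcal X_\eta,\Delta}(v)\ge\gamma A^\sharp(v).$$
After decreasing $\gamma$ independently of $\eta$, both inequalities also hold for divisors centered over $S\setminus0$.

So they hold for all components of the snc boundary on a common equivariant log resolution of $(\mathcal X_\eta,\Delta+\operatorname{div}(st))$ and $(X_S,\Delta_S)$. By the formula for log discrepancies on an snc pair, they then hold for all valuations. The lemma follows. ∎

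**Lemma 4.5.** *There is an integer $q>0$ such that $qL$ is Cartier on $\mathcal X_\eta$ for all regular $\eta$.*

*Proof.* Fix $r$ and sections $f_0,\dots,f_{n+2}\in\mathcal E_{r,0}$ such that the ratios $f_i/f_0$, for $i\geq1$, are algebraically independent over $k$. Fix also $0\ne g\in\mathcal E_{r,\varepsilon_0}$.

Take large divisible integers $a,b$ with $b/(a+b)=\eta/\varepsilon_0$. Then $b\le a$. Put $m=r(a+b)$, and let $U\subset\mathcal E_{m,\eta}$ consist of the sections $P(f_0,\dots,f_{n+2})g^b$ with $P$ homogeneous of degree $a$. We have $\dim U\ge a^{n+2}/(n+2)!$.

The $f_i$ and $g$ extend to sections of fixed line bundles on a smooth compactification of $Y_0$. So every nonzero $f\in U$, viewed as a section of $mH_\eta$, has multiplicity at most $Ca$ at every point of $Y_0$. Its log canonical threshold is thus at least $1/(Ca)$, that is, $w(f)\le Ca\,A_{Y_0}(w)$ for every valuation $w$.

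Let $w$ be centered at a closed point $x\in\mathcal X_\eta$, with finite log discrepancy. Choose $f'\in\mathcal E_{m,\eta}$ that generates $mL_\eta$ at $x$. As $f'$ is a regular section on $Y_0$, Lemma 4.4 gives
$$w(f/f')\le C_2\,a\,A_{\mathcal X_\eta,\Delta}(w)\qquad\text{for }0\ne f\in U,$$
where $C_2$ is independent of $\eta$, $x$, $w$ and $a$.

Thus $U/f'$ injects into the quotient of $\mathcal O_x$ by the ideal $\{w>C_2aA_{\mathcal X_\eta,\Delta}(w)\}$. Letting $a\to\infty$, we get
$$A_{\mathcal X_\eta,\Delta}(w)^{n+2}\operatorname{vol}(w)\ge C_2^{-(n+2)}.$$
Now apply (B3) to a fixed multiple of $L$ that is Cartier on $\mathcal X^\circ$. ∎

**Proposition 4.6.** *There is a locally stable equivariant extension $\mathcal X\to S$ on which $L$ is an adjoint polarization.*

*Proof.* Put $\varepsilon_*=\min\{\varepsilon_0/2,\ 1/(4(n+2)q)\}$ and let $\eta<\varepsilon_*$ be regular. By the cone theorem, the cone of curves of $\mathcal X_\eta$ over $S$ is generated by its $D$-nonnegative part and by curves $C_j$ with $0<-(D\cdot C_j)\le2(n+2)$.

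On the $D$-nonnegative part, $L_{2\varepsilon_*}=L_\eta+(2\varepsilon_*-\eta)D$ is nonnegative. For the curves $C_j$, ampleness of $L_\eta$ gives $(L\cdot C_j)>0$. Hence $(L\cdot C_j)\ge1/q$ by Lemma 4.5, and so $(L_{2\varepsilon_*}\cdot C_j)\ge0$.

Thus $L_{2\varepsilon_*}$ is nef over $S$, and $L_\varepsilon$ is ample on $\mathcal X_\eta$ for $\eta\le\varepsilon\le\varepsilon_*$. In particular $\mathcal X_\eta=\mathcal X_{\varepsilon_*}$. Since $\eta$ can be arbitrarily small, $\mathcal X=\mathcal X_{\varepsilon_*}$ has the required property. It is locally stable by Lemma 4.4. ∎

### 4.5. K-semistability of the new fiber

The next lemma uses the familiar device of composing an arc in a Hilbert scheme with a one-parameter subgroup.

**Lemma 4.7.** *Let $(\mathcal T,\Delta,L)$ be a locally stable family over a smooth curve germ with parameter $z$, with $L$ nef and $(L^n\cdot\mathcal T_0)>0$. Let $(\mathcal U,\mathcal L)$ be a nef test configuration of $\mathcal T_0$. Write $\mathcal T^{(e)}$ for the base change of $\mathcal T$ by $z=\tau^e$.*

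*For $e\gg0$ there is a flat projective family $\mathcal W$ that agrees with $\mathcal T^{(e)}$ over $\tau\ne0$, carries an extension of $L$ that is nef on its special fiber, and satisfies*
$$\operatorname{CM}(\mathcal W)-\operatorname{CM}(\mathcal T^{(e)})\le\operatorname{Fut}(\mathcal U).$$

*Proof.* By (CM1) we may assume that $\mathcal U$ dominates $\mathcal T_0\times\mathbb A^1$. Then there is an ample $H$ on $\mathcal T$ whose restriction to $\mathcal T_0$ extends to a linearized ample $\mathcal H$ on $\mathcal U$.

Embed $\mathcal T$ in a product of two projective spaces by a common large multiple of $H$ and $H+L$. Embed $\mathcal U$ in the same way by $\mathcal H$ and $\mathcal H+\mathcal L$. For suitable bases, $\mathcal U$ is the closure of the orbit $\rho(\tau)\mathcal T_0$ of a one-parameter subgroup $\rho$ of the product of the general linear groups. Both $L$ and $\mathcal L$ are restrictions of the same rational multiple of $\mathcal O(-1,1)$.

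Let $h(z)$ be the tuple of Hilbert points of $\mathcal T_z$ and of the fibers of the components of $\Delta$. In Plücker coordinates that diagonalize $\rho$, the point $\rho(\tau)h(z)$ is $[\tau^{a_j}h_j(z)]_j$. If $e-1>\max|a_i-a_j|$, the map
$$(\tau,y)\longmapsto\rho(\tau)\,h(y\tau^{e-1})$$
is therefore regular near the origin. The family it defines restricts to $\mathcal U$ on $y=0$, and is identified with the pullback of $\mathcal T$ over $\tau\ne0$.

Apply (CM2) to this family and the pullback of $\mathcal T$. Restricting to $y=0$ shows that the constant in (CM2) is $\operatorname{Fut}(\mathcal U)$. The restriction to $y=\tau$ is the required $\mathcal W$, since its special fiber is $(\mathcal U_0,\mathcal L)$. ∎

*Proof of Theorem 1.1.* Existence is Proposition 4.6. Any extension as in the theorem is normal, and its fiber over $0$ has codimension two. So it equals $\mathcal X_\varepsilon$ for small $\varepsilon>0$, which proves uniqueness.

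The families $\mathcal X$ and $X_S$ are identified away from $\operatorname{div}(t)$. The constant in (CM2), computed at a general point of $\operatorname{div}(t)$, is the number $d=0$ of (4.1). Let $B'\subset S$ be the smooth curve $s=t$, and let $\mathcal T=\mathcal X|_{B'}$. Then $\operatorname{CM}(\mathcal T)=\operatorname{CM}(X_{B'})$.

Given a nef test configuration $\mathcal U$ of the fiber over $0$, choose $\mathcal W$ as in Lemma 4.7. By Corollary 3.2, applied to a base change of $X$,
$$\operatorname{Fut}(\mathcal U)\ge\operatorname{CM}(\mathcal W)-\operatorname{CM}(\mathcal T^{(e)})=\operatorname{CM}(\mathcal W)-\operatorname{CM}(X_{B'}^{(e)})\ge0 .$$
So the fiber over $0$ is K-semistable. ∎

*Proof of Corollary 1.2.* Glue the two families over the punctured surface in case (ST), and apply Theorem 1.1. The restrictions of $\mathcal X$ to $s=0$ and to $t=0$ are test configurations of the two special fibers, with the same central fiber. The first has Futaki invariant $d=0$, by (CM2) applied to the curve $s=0$. The same holds for the second by symmetry. ∎

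## 5. The automorphism group

In this section we apply Theorem 1.1 to two trivial families glued along a unipotent loop.

*Proof of Theorem 1.3.* Let $U\ne1$ be the unipotent radical of $\operatorname{Aut}(X,\Delta,L)$, and choose a closed embedding $\iota\colon\mathbb G_a\to U$ of groups. Take $B=\mathbb A^1$ with coordinate $\pi$, and glue two copies of $X\times B$ by $g=\iota(1/\pi)$.

Let $\mathcal X\to S$ be the extension in case (ST). By Corollary 1.2, its restriction to $s=0$ has all the required properties, provided that the fiber over $0$ is not isomorphic to $(X,\Delta,L)$. Suppose that it is isomorphic.

Then $L$ is ample on $\mathcal X$. Replace $L$ by a large divisible multiple, which does not change the identity component of $G=\operatorname{Aut}(X,\Delta,L)$. The bundle of projective frames of the direct image of $L$ maps to a product of a Hilbert scheme and Chow varieties, by recording each fiber together with its boundary [Kol96, I.3]. The image lies in a single orbit. As the frame bundle is smooth, the morphism factors through that orbit. Hence $\mathcal X$ is associated with a $\mathbb G_m$-equivariant $G$-torsor on $S$.

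After completing along $\pi=0$, such a torsor is induced by a one-parameter subgroup $\lambda$ of $G$. This is shown in the proof of [ABHLX20, Proposition 4.4], by lifting an equivariant section from the point $0$. It follows that
$$g=a\,\lambda(\pi)\,b\qquad\text{with }a,b\in G(k[[\pi]]).$$
Projecting to $G/U$, we see that the image of $\lambda(\pi)$ lies in $(G/U)(k[[\pi]])$. So $\lambda$ is trivial in $G/U$, and hence trivial, because $U$ is unipotent. But then $\iota(1/\pi)\in G(k[[\pi]])$, which is false. ∎

## 6. Failure of semiampleness

In this section we prove Proposition 1.4. The obstruction is a non-torsion line bundle of degree zero, as in Zariski's example. We check K-semistability by constructing metrics of almost constant scalar curvature, as is done for a different example in [TZ26].

### 6.1. The family

Let $C_1$ be a complex elliptic curve, with a line bundle $P_1$ of degree $2$ and a non-torsion line bundle $Q_1$ of degree $0$. Let $C_2$ be a hyperelliptic curve of genus $5$, with hyperelliptic line bundle $P_2$ and a line bundle $Q_2$ of degree $3$. On $C_1\times C_2$ put
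$$E_0=Q_1\boxtimes Q_2,\qquad E_1=E_0\otimes(P_1\boxtimes P_2^{-1}).$$
Their bidegrees are $(0,3)$ and $(2,1)$. Choose a tensor of rank two
$$\xi\in H^1(C_1,P_1^{-1})\otimes H^0(C_2,P_2)\subset\operatorname{Ext}^1(E_1,E_0).$$
Since $P_2$ is base point free, $\xi$ is nonzero on every curve $C_1\times\{y\}$.

On $C_1\times C_2\times\mathbb A^2_{s,t}$, let $E$ be the extension of $E_1^{\oplus2}$ by $E_0$ with class $(s\xi,t\xi)$. Let $\mathcal X=\mathbb P(E)$ be its bundle of rank one quotients, and let $L=\mathcal O(1)$. This is a smooth $\mathbb G_m^2$-equivariant family of fourfolds over $\mathbb A^2$, and $L$ is relatively nef. Taking $\pi=st$ or $\pi=s$ and localizing gives families of type (ST) and (Θ).

All fibers over nonzero points are isomorphic to $Y=\mathbb P(E'\oplus E_1)$, where $E'$ is the extension with class $\xi$. We check that $E'$ is ample, so that $L$ is ample on $Y$.

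On $\mathbb P(E')$, the nef class $\mathcal O(1)$ is numerically the sum of the divisor $\mathbb P(E_1)$ and the pullback of $Q_2$, and it is ample on $\mathbb P(E_1)$. So it has positive degree on every subvariety that meets $\mathbb P(E_1)$. Over each $C_1\times\{y\}$, the complement of $\mathbb P(E_1)$ is a nontrivial torsor under a line bundle. It contains no complete curve, because averaging such a curve would give a section. A subvariety disjoint from $\mathbb P(E_1)$ is therefore finite over $C_2$, and again has positive degree. Nakai's criterion applies.

### 6.2. K-semistability

The central fiber is $\mathbb P(E_0\oplus E_1^{\oplus2})$. For small rational $\delta>0$, let $L^\delta$ be the sum of $L$ and a class of degree $2\delta$ pulled back from $C_1$.

We use the Calabi ansatz with one blown-down end [ACGT08, §1]. The momentum interval is $[0,1]$. At level $x$, the factors $\mathbb P^1$, $C_1$ and $C_2$ have areas $x$, $2(x+\delta)$ and $3-2x$. Put
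$$p(x)=x(x+\delta)\big(\tfrac32-x\big),\qquad \Phi(x)=x^2(1-x)\Big(\tfrac{3\delta}2+\big(\tfrac12-\delta\big)x\Big).$$
The profile $\Phi/p$ is smooth on $[0,1]$ and positive on $(0,1)$. It vanishes at the two ends, with derivatives $1$ and $-1$. So it defines a Kähler metric in $c_1(L^\delta)$. Up to a fixed normalization, the scalar curvature is
$$\operatorname{Scal}=\frac2x-\frac4{\frac32-x}-\frac{\Phi''}{p}=\frac{\delta\,(9-12x)}{(x+\delta)(\frac32-x)} .$$
Hence $\int_0^1\operatorname{Scal}^2p\,dx=O(\delta^2)$.

These metrics deform to the nearby fibers, which are all isomorphic to $Y$. So the class $c_1(L^\delta)$ on $Y$ contains metrics with $\|\operatorname{Scal}-\overline{\operatorname{Scal}}\|_{L^2}=O(\delta)$. By Donaldson's lower bound on the Calabi functional [Don05], every ample test configuration $\mathcal U$ of $(Y,L^\delta)$ satisfies
$$\operatorname{Fut}(\mathcal U)\ge-C\delta\,\|\mathcal U\|_2 .$$

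Take an ample test configuration of $(Y,L)$ that dominates $Y\times\mathbb A^1$, and add to it the pullback of the nef class $L^\delta-L$. Its Futaki invariant and norm are continuous in $\delta$, so letting $\delta\to0$ gives $\operatorname{Fut}\ge0$. By Section 2.2 such test configurations suffice. Hence $(Y,L)$ is K-semistable.

### 6.3. Proof of Proposition 1.4

We have shown that the restriction of $\mathcal X$ to $S\setminus0$ satisfies the hypotheses of Theorem 1.1. Suppose that its section ring were finitely generated. Its Proj would be isomorphic to $\mathcal X$ in codimension one, and $L$ would be ample on it. Since $L$ is nef on $\mathcal X$, the negativity lemma shows that the two pullbacks of $L$ to a common resolution would agree. So $L$ would be semiample on $\mathcal X$.

However, the quotient $E_0$ defines a section of the central fiber over $C_1\times C_2$. On the curves $C_1\times\{y\}$ in this section, $L$ restricts to $Q_1$, and no positive power of $Q_1$ has a nonzero section. This is a contradiction. ∎
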